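\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\bM{\mathbb{M}}
\def\cH{\mathcal{H}}
\def\cA{\mathcal{A}}
\def\cR{\mathcal{R}}
\def\oA{\overline{\mathcal{A}}}
\def\us{\underline{s}}
\def\bi{\mathbf{i}}
\def\Tr{\mathrm{Tr}\,}
\def\eps{\varepsilon}
\def\ffi{\varphi}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\allowdisplaybreaks

\centerline{\LARGE Dynamical entropy equals mean entropy}
\medskip
\centerline{\LARGE for equilibrium states of quantum lattice systems}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Connes--Narnhofer--Thirring entropy of the lattice translations equals the
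mean entropy in every translation-invariant equilibrium state of a quantum spin or fermion
lattice system. This holds for all absolutely summable interactions, in all dimensions and at
all positive temperatures, without any uniqueness or clustering assumption. For an arbitrary
invariant state we obtain a limit formula for the dynamical entropy and two-sided bounds in
terms of conditional entropy. The main tool is the variational expression of Kosaki and Hiai,
applied to the commutant of the system. An example shows that the equality can fail outside
equilibrium, even when the GNS vector is separating.

\bigskip\noindent
{\it Keywords and phrases:}
CNT entropy, mean entropy, equilibrium state, conditional entropy, relative modular operator,
variational expression, standard form.

\bigskip\noindent
{\it Mathematics Subject Classification 2020:} 46L55, 82B10, 37A35, 81P17
\end{abstract}

\section{Introduction}

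For a classical lattice system, the Kolmogorov--Sinai entropy of the translations is the
entropy per site. In this way a thermodynamic quantity becomes an invariant of a dynamical
system. Both notions have quantum versions. The \emph{mean entropy} of a translation-invariant
state $\omega$ of a quantum system on $\bZ^\nu$ is
\begin{align}\label{F-1.1}
s(\omega):=\lim_{n\to\infty}{S(\Lambda_n)\over n^\nu},
\end{align}
where $S(\Lambda_n)$ is the von Neumann entropy of $\omega$ in a cube of side $n$. The
\emph{dynamical entropy}, or \emph{CNT entropy}, $h(\omega)$ was introduced in 1987 by Connes,
Narnhofer and Thirring \cite{CNT}, following the tracial theory of Connes and St\o rmer
\cite{CS}, and was extended to $\bZ^\nu$-actions by Hudetz \cite{Hu}. It is defined through
decompositions of the state of the infinite system. The monograph \cite{NS2} gives an account
of the theory.

One always has $h(\omega)\le s(\omega)$, and the problem of when
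\begin{align}\label{F-1.2}
h(\omega)=s(\omega)
\end{align}
goes back to \cite{CNT}, where equality was obtained in some cases. The proofs of \eqref{F-1.2}
known to us use either an explicit form of the state, as for quasi-free states \cite{SV} and
quantum Markov chains \cite{Pa}, or strong clustering and locality properties, as for
one-dimensional Gibbs states \cite{CNT,GN}. Moriya \cite{Mor} proved that the supremum in the
Gibbs variational principle does not change when $s$ is replaced by $h$; see also \cite{NS1}.
This does not show that a given equilibrium state attains the new supremum. Araki and Moriya
\cite[\S13]{AM} extended Moriya's theorem to fermions and recorded \eqref{F-1.2} as an open
question.

In this paper we prove \eqref{F-1.2} for all equilibrium states of absolutely summable
interactions, including those at a phase transition. It follows from the bounds
\begin{align}\label{F-1.3}
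\us(\omega)\le h(\omega)\le\min\{s(\omega),\,s(\omega)+\us(\omega)\},\qquad
\us(\omega):=\lim_{n\to\infty}{S(\Lambda_n|\Lambda_n^c)\over n^\nu},
\end{align}
which hold for every invariant state. Here $S(\Lambda_n|\Lambda_n^c)$ is the entropy of a cube
conditioned on its whole exterior. The definitions are collected in Section 2.

Our method comes from Hiai's treatment \cite{Hi} of standard $f$-divergences, which extends
work of Kosaki \cite{Ko1,Ko2}. A function of the relative modular operator is written as an
integral of resolvents, and each resolvent as an infimum over test elements, which can be taken
from any dense subalgebra. In Section 3 we apply this to the logarithm and to the square root.
The first application shows that the conditional entropy of a cube reappears, with the opposite
sign, when the cube is conditioned on a large finite part of the commutant. The second allows
us to replace arbitrary decompositions of $\omega$ by local ones. Decompositions induced by
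local operators through the modular structure already occur in \cite{CNT}. The new point is that
they can be estimated by entropy inequalities alone, with no control of the modular group.

In Section 4 we derive a limit formula for $h(\omega)$ (Theorem \ref{T-4.2}) and the bounds
\eqref{F-1.3} (Theorem \ref{T-4.4}). Section 5 specializes them to equilibrium states (Theorem
\ref{T-5.2}). Appendix A shows that some hypothesis is needed: on the spin-$1/2$ chain there
are invariant states with separating GNS vector for which $s$ is almost $\log2$ and $h$ is
almost $0$. In particular, the unrestricted equality asserted in the preprint \cite{Moh} cannot
hold for the entropy of \cite{CNT}.

\section{Definition of the entropies}

\subsection{Relative modular operators and conditional entropy}

Let $M$ be a von Neumann algebra in standard form on $\cH$, with modular conjugation $J$. For
$\sigma\in M_*^+$, let $\xi_\sigma=J\xi_\sigma$ be its vector in the natural cone and
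$p_\sigma\in M$ its support. Then $p'_\sigma:=Jp_\sigma J$ is the projection onto
$\overline{M\xi_\sigma}$. We need the following facts on the relative modular operator
$\Delta_{\rho,\sigma}$; see \cite{Ar} or \cite[\S2]{Hi}. Its support is $p_\rho p'_\sigma$, the
space $M\xi_\sigma+(1-p'_\sigma)\cH$ is a core for its square root, and
\begin{align}
\Delta_{\rho,\sigma}^{1/2}(x\xi_\sigma+\eta)&=Jp_\sigma x^*\xi_\rho,\qquad
x\in M,\ \eta\in(1-p'_\sigma)\cH, \label{F-2.1}\\
\Delta_{\sigma,\rho}&=J\Delta_{\rho,\sigma}^{-1}J, \label{F-2.2}
\end{align}
where the inverse is taken on the support. The relative entropy is
$D(\sigma\|\rho)=-\int\log\lambda\,d\mu(\lambda)$, where $\mu$ is the spectral measure of
$\Delta_{\rho,\sigma}$ in the vector $\xi_\sigma$.

Fix a unit vector $\xi\in\cH$ and denote its vector state by $\omega$. Let $A\cong\bM_q$ be a
unital matrix algebra on $\cH$ with matrix units $e_{ij}$, and let $B\subset A'$ be a von
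Neumann algebra. On $A\vee B\cong A\otimes B$ consider the functional
\begin{align}\label{F-2.3}
\rho_B(x):=\sum_{i,j}\<e_{ij}\xi,xe_{ij}\xi\>=(\mathrm{Tr}\otimes\omega|_B)(x).
\end{align}
The \emph{conditional entropy} is
$$
S(A|B):=-D(\omega|_{A\vee B}\|\rho_B).
$$
We have $\rho_B(1)=q$, and $\omega|_{A\vee B}\le q\rho_B$ because $\xi=\sum_ie_{ii}\xi$. Hence
$|S(A|B)|\le\log q$. If $B$ is a matrix algebra, then $S(A|B)=S(A\vee B)-S(B)$ in terms of von
Neumann entropies. If an increasing sequence $B_r$ generates $B$, the martingale convergence
theorem \cite[Theorem 4.1(v)]{Hi} gives
\begin{align}\label{F-2.4}
S(A|B_r)\ \searrow\ S(A|B).
\end{align}

For matrix algebras we use freely the monotonicity of relative entropy and its standard
consequences \cite{OP}. These include strong subadditivity, the concavity of $S(A|B)$ in the
state, and the inequalities $|S(A|B)|\le S(A)$ and $S(A|B)+S(A|B_1)\ge0$ for mutually commuting
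$A,B,B_1$.

\subsection{Lattice systems}

Let $\cA$ be either the spin algebra $\bigotimes_{\bZ^\nu}\bM_d$ or the CAR algebra on $\bZ^\nu$
with $\log_2d$ modes at each site. In both cases a finite set $X\subset\bZ^\nu$ has a local
algebra $\cA_X\cong\bM_{d^{|X|}}$, and the translations $\tau_x$ map $\cA_X$ onto $\cA_{X+x}$.
In the fermion case \emph{even} and \emph{odd} refer to the usual grading. In the spin case all
elements and functionals are declared even. If $X\cap Y=\emptyset$, then even elements of
$\cA_X$ commute with $\cA_Y$, and odd elements of $\cA_X$ anticommute with odd elements of
$\cA_Y$. We put
$$
\Lambda_n:=\{0,\dots,n-1\}^\nu,\qquad\Lambda_n^r:=\{-r,\dots,n+r-1\}^\nu.
$$

Let $\omega$ be a translation-invariant state of $\cA$. It is automatically even \cite{AM}.
Write $\rho_X$ for its density matrix on $\cA_X$ and $S(X)$ for the entropy of $\rho_X$. Two
familiar properties of spin systems hold for fermions as well.

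\begin{itemize}
\item[(a)] For any matrix algebra $B$ and any state of $\cA\otimes B$, the function
$f(X):=S(\cA_X\otimes B)$ satisfies
$$
f(X\cup Y)+f(X\cap Y)\le f(X)+f(Y).
$$
Indeed, the trace-preserving conditional expectations $E_X$ onto $\cA_X$ satisfy
$E_XE_Y=E_{X\cap Y}$ \cite{AM}. After tensoring them with $\mathrm{id}_B$, the inequality for a
state $\psi$ of $\cA_{X\cup Y}\otimes B$ reads
$D(\psi\|\psi E_X)\ge D(\psi E_Y\|\psi E_XE_Y)$.
\item[(b)] If $V$ is the disjoint union of $X_1,\dots,X_k$, then the $\rho_{X_l}$ are even and
commute. Their product is the density matrix of a state $\psi$ of $\cA_V$, called the
\emph{product state}. It agrees with $\omega$ on each $\cA_{X_l}$ and factorizes on products of
even elements of these algebras. Moreover $S(\psi)=\sum_lS(X_l)$ and
$D(\omega|_{\cA_V}\|\psi)=\sum_lS(X_l)-S(V)$.
\end{itemize}

\begin{definition}\label{D-2.1}\rm
For a finite set $X$, the entropy of $X$ conditioned on its exterior (cf.\ \cite{AS}) is
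$$
S(X|X^c):=\inf_{V\supset X}\{S(V)-S(V\setminus X)\},
$$
where $V$ runs over finite sets. By (a), the infimum is a decreasing limit as
$V\nearrow\bZ^\nu$.
\end{definition}

From now on, whenever $\omega$ is a state of $\cA$, we let $M:=\pi_\omega(\cA)''$ act in its
standard form, regard $\cA$ as a subalgebra of $M$, and put $\xi:=\xi_\omega$. We do not assume
that $\omega$ is faithful on $M$.

\begin{lemma}\label{L-2.2}
For finite sets $X\subset V$,
\begin{align}\label{F-2.5}
S(\cA_X|\cA_X'\cap\cA_V)=S(V)-S(V\setminus X),\qquad S(\cA_X|\cA_X'\cap M)=S(X|X^c).
\end{align}
The limit $\us(\omega)$ in \eqref{F-1.3} exists and equals
$\sup_nn^{-\nu}S(\Lambda_n|\Lambda_n^c)$.
\end{lemma}

\begin{proof}
The first equality is clear for spins. For fermions, let $u\in\cA_X$ be an even self-adjoint
unitary implementing the grading on $\cA_X$. In terms of even and odd parts,
$a_++a_-\mapsto a_++ua_-$ is an isomorphism of $\cA_{V\setminus X}$ onto $\cA_X'\cap\cA_V$. It
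preserves $\omega$, since $\omega$ is even, and the first equality follows. The algebras
$\cA_X'\cap\cA_V$ generate $\cA_X'\cap M$, so \eqref{F-2.4} gives the second.

For disjoint $X,Y\subset V$, removing first $Y$ and then $X$ from $V$ shows that
$$
S(V)-S(V\setminus(X\cup Y))\ge S(Y|Y^c)+S(X|X^c).
$$
Thus $S(X|X^c)$ is superadditive. It is also translation-invariant and bounded in modulus by
$|X|\log d$. Packing a large cube with translates of $\Lambda_n$ gives the last assertion.
\end{proof}

\subsection{CNT entropy $h(\omega)$}

A \emph{decomposition} of $\omega$ is a finite family $(\omega_i)$ of positive functionals on
$\cA$ with sum $\omega$. Its weights are $\lambda_i:=\omega_i(1)$, and their Shannon entropy is
denoted by $H(\lambda)$. Its Holevo quantity on $X$ is
$$
\chi((\omega_i);X):=S(X)-\sum_i\lambda_iS(\lambda_i^{-1}\omega_i|_{\cA_X}),
$$
where terms of weight zero are omitted. Suppose that the index is a tuple
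$\bi=(i_1,\dots,i_k)$. Summing over all entries but the $l$th gives a marginal decomposition
$(\omega_i^l)$ with weights $\lambda^l$. For finite sets $X_1,\dots,X_k$ put
\begin{align}\label{F-2.6}
\mathcal{E}((\omega_\bi)):=H(\lambda)-\sum_{l=1}^kH(\lambda^l)
+\sum_{l=1}^k\chi((\omega_i^l);X_l),
\end{align}
and let $H_\omega(X_1,\dots,X_k)$ be the supremum of \eqref{F-2.6} over all such
decompositions. By the Kolmogorov--Sinai type theorem of \cite{CNT,Hu}, the CNT entropy of the
translations is
\begin{align}\label{F-2.7}
h(\omega)=\sup_n\lim_{m\to\infty}m^{-\nu}H_\omega(\Lambda_n+x:x\in\Lambda_m).
\end{align}
The reader may take \eqref{F-2.7} as the definition. Adding a set to the list cannot decrease
$H_\omega$, since the new index can be given a single value.

\begin{lemma}\label{L-2.3}
If $X_1,\dots,X_k\subset V$, then
$$
\mathcal{E}((\omega_\bi))\le\chi((\omega_\bi);V)\le\min\{S(V),\,S(V)+S(V|V^c)\}.
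$$
\end{lemma}

\begin{proof}
The decomposition defines a joint state of $\cA_V$ and a classical variable
$Z=(Z_1,\dots,Z_k)$ with law $\lambda$. By strong subadditivity,
$$
\mathcal{E}((\omega_\bi))=H(\lambda)-\sum_lS(Z_l|\cA_{X_l})
\le H(\lambda)-\sum_lS(Z_l|\cA_V)\le H(\lambda)-S(Z|\cA_V),
$$
and the last expression is $\chi((\omega_\bi);V)$. It is clearly at most $S(V)$. Now let
$W\supset V$ and $B:=\cA_V'\cap\cA_W$, and write $S_\bi$ for entropies in the state
$\lambda_\bi^{-1}\omega_\bi$. By concavity,
$$
-\sum_\bi\lambda_\bi S_\bi(\cA_V)\le\sum_\bi\lambda_\bi S_\bi(\cA_V|B)\le S(\cA_V|B).
$$
Letting $W\nearrow\bZ^\nu$ and using \eqref{F-2.5} completes the proof.
\end{proof}

\section{Variational expression and the commutant}

We begin with the resolvent identity behind the variational expressions of \cite{Ko1,Ko2} and
\cite[Theorem 3.5]{Hi}. We include the proof, because we need it for a general vector.

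\begin{lemma}\label{L-3.1}
Let $M$ be any von Neumann algebra in standard form and $L\subset M$ a strongly dense unital
$*$-subalgebra. For $\rho,\sigma\in M_*^+$, $\zeta\in p'_\sigma\cH$ and $t>0$,
\begin{align}\label{F-3.1}
\<\zeta,\Delta_{\rho,\sigma}(\Delta_{\rho,\sigma}+t)^{-1}\zeta\>
=\inf_{x\in L}\bigl\{\|\zeta-x\xi_\sigma\|^2+t^{-1}\rho(xx^*)\bigr\}.
\end{align}
\end{lemma}

\begin{proof}
Write $\Delta:=\Delta_{\rho,\sigma}$. By the spectral theorem, the left-hand side is the minimum
of $\|\zeta-\eta\|^2+t^{-1}\|\Delta^{1/2}\eta\|^2$, attained at $\eta=t(\Delta+t)^{-1}\zeta$.
The infimum over a core is the same. A component of $\eta$ in $(1-p'_\sigma)\cH$ can only
increase the expression, so we may take $\eta=x\xi_\sigma$ with $x\in M$. Then
$\|\Delta^{1/2}\eta\|^2=\rho(xp_\sigma x^*)\le\rho(xx^*)$ by \eqref{F-2.1}. Replacing $x$ by
$xp_\sigma$ leaves $\eta$ unchanged and turns the inequality into an equality. This proves
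\eqref{F-3.1} for $L=M$. The general case follows because the expression in braces is
strongly* continuous in $x$ and $L$ is strongly* dense.
\end{proof}

The lemma will be combined with the formulas
\begin{align}\label{F-3.2}
-\log\lambda=\int_0^\infty\biggl({1\over1+t}-{\lambda\over\lambda+t}\biggr){dt\over t},\qquad
\lambda^{1/2}={1\over\pi}\int_0^\infty{\lambda\over\lambda+t}\,{dt\over t^{1/2}}.
\end{align}
For fixed $\lambda$ the first integrand has constant sign. Hence Fubini's theorem applies to it
for every measure for which $\log\lambda$ is integrable.

The next lemma is one half of the duality of conditional entropies in a pure state. The duality
is well known for matrices; see \cite{Xu,LL} for related results on von Neumann algebras. The
variational expression gives a direct proof with no faithfulness assumption.

\begin{lemma}\label{L-3.2}
Let $\omega$ be a normal state of $M$, $\xi=\xi_\omega$, and let $A\cong\bM_q$ be a unital
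subalgebra of $M$. Then
$$
S(A|M')\le-S(A|A'\cap M).
$$
\end{lemma}

\begin{proof}
Let $\rho:=\rho_{A'\cap M}$ on $M$ and $\rho':=\rho_{M'}$ on $A\vee M'$ be as in \eqref{F-2.3}.
Let $\mu$ be the spectral measure of $\Delta_{\rho,\omega}$ in $\xi$. Its first moment is at
most $q$, and $\int\log\lambda\,d\mu=S(A|A'\cap M)$ is finite. So $\mu$ is a probability measure
on $(0,\infty)$ for which $\log\lambda$ is integrable. The same reasoning applies to $A\vee M'$
in its own standard form. Therefore \eqref{F-3.1} and \eqref{F-3.2} give
\begin{align}\label{F-3.3}
-S(A|M')=\int_0^\infty\biggl({1\over1+t}-K(t)\biggr){dt\over t},
\end{align}
where
$$
K(t):=\inf_{y\in A\vee M'}\bigl\{\|\xi-y\xi\|^2+t^{-1}\rho'(yy^*)\bigr\}.
$$

We construct test elements for $K(t)$. For $x\in M$ we have
$\sum_{i,j}\|xe_{ij}\xi\|^2=\|x\xi_\rho\|^2$. Hence there are $v_{ij}\in M'$, vanishing on
$(1-p'_\rho)\cH$, such that
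$$
v_{ij}x\xi_\rho=xe_{ij}\xi\quad(x\in M),\qquad\sum_{i,j}v_{ij}^*v_{ij}=p'_\rho.
$$
Given $x\in M$, put $y:=\sum_{i,j}e_{ij}\,JxJ\,v_{ij}^*\in A\vee M'$. Then
\begin{align*}
y\xi&=JxJ\sum_{i,j}v_{ij}^*v_{ij}\xi_\rho=Jx\xi_\rho, \\
\rho'(yy^*)&=\sum_{i,j}\|v_{ij}Jx^*\xi\|^2\le\|x^*\xi\|^2=\omega(xx^*).
\end{align*}
Since $\omega\le q\rho$, we have $p_\rho\xi=\xi$, and so $p'_\rho\xi=\xi$ because $J\xi=\xi$.
We can thus apply Lemma \ref{L-3.1} to $\Delta_{\omega,\rho}$ with $\zeta=\xi$. Together with
\eqref{F-2.2} this yields
\begin{align*}
K(t)&\le\inf_{x\in M}\bigl\{\|\xi-x\xi_\rho\|^2+t^{-1}\omega(xx^*)\bigr\} \\
&=\<\xi,\Delta_{\omega,\rho}(\Delta_{\omega,\rho}+t)^{-1}\xi\>
=\int{\lambda^{-1}\over\lambda^{-1}+t}\,d\mu(\lambda).
\end{align*}
Substituting in \eqref{F-3.3} and using \eqref{F-3.2}, we obtain
$-S(A|M')\ge\int\log\lambda\,d\mu$, as required.
\end{proof}

We return to an invariant state $\omega$ of $\cA$. The algebras $\oA_X:=J\cA_XJ$ generate $M'$,
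and the entropy of $\xi$ on $\oA_X$ is $S(X)$. The joint state of $\cA$ and $J\cA J$ is the
purification of Woronowicz \cite{Wo}. It is described by the first of the sesquilinear forms
$$
(b,a):=\<\xi,aJbJ\xi\>\quad(a,b\in\cA),\qquad
(b,a)_V:=\Tr\rho_V^{1/2}a\rho_V^{1/2}b^*\quad(a,b\in\cA_V).
$$
The second form is the same construction carried out in the standard form of $\cA_V$.

\begin{lemma}\label{L-3.3}
For every local element $a$ we have $(a,a)_V\searrow(a,a)\ge0$ as $V\nearrow\bZ^\nu$.
Consequently,
$$
Q_V(b,a):=(b,a)_V-(b,a)
$$
is positive semidefinite on $\cA_V$, and $(\tau_x(b),\tau_x(a))=(b,a)$ for all $x\in\bZ^\nu$.
\end{lemma}

\begin{proof}
By \eqref{F-2.1}, $(a,a)=\<Ja^*\xi,a\xi\>=\<\Delta_{\omega,\omega}^{1/2}a\xi,a\xi\>$. Apply
\eqref{F-3.1} with $L=\bigcup_V\cA_V$ and $\zeta=a\xi$. By \eqref{F-3.2},
$$
(a,a)={1\over\pi}\int_0^\infty
\inf_{x\in L}\bigl\{\omega((a-x)^*(a-x))+t^{-1}\omega(xx^*)\bigr\}{dt\over t^{1/2}}.
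$$
For $a\in\cA_V$, the finite number $(a,a)_V$ is given by the same formula with $\cA_V$ in place
of $L$. The integrands decrease pointwise to the one displayed, so dominated convergence gives
the first assertion. Translation invariance follows from that of $\omega$ by polarization.
\end{proof}

\begin{prop}\label{P-3.4}
For every translation-invariant state $\omega$,
$$
\lim_{m\to\infty}m^{-\nu}S(\cA_{\Lambda_m}|\oA_{\Lambda_m})=-\us(\omega).
$$
\end{prop}

\begin{proof}
Fix $n$ and $\eps>0$. By Lemmas \ref{L-2.2} and \ref{L-3.2} and by \eqref{F-2.4}, there is an
$r$ such that
\begin{align}\label{F-3.4}
S(\cA_{\Lambda_n}|\oA_{\Lambda_n^r})\le-S(\Lambda_n|\Lambda_n^c)+\eps.
\end{align}
By Lemma \ref{L-3.3}, this remains true when both cubes on the left are translated by the same
vector. For $m>2r$, the cube $\Lambda_m$ contains $k:=\lfloor(m-2r)/n\rfloor^\nu$ disjoint cubes
$\Lambda_n+x_l$ with $\Lambda_n^r+x_l\subset\Lambda_m$. By property (a), the function
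$X\mapsto S(\cA_X|\oA_{\Lambda_m})$ is subadditive on disjoint sets. Moreover, conditional
entropy can only increase when the conditioning algebra is made smaller. Hence
\begin{align*}
S(\cA_{\Lambda_m}|\oA_{\Lambda_m})
&\le\sum_{l=1}^kS(\cA_{\Lambda_n+x_l}|\oA_{\Lambda_n^r+x_l})+(m^\nu-kn^\nu)\log d \\
&\le k\{-S(\Lambda_n|\Lambda_n^c)+\eps\}+o(m^\nu).
\end{align*}
Divide by $m^\nu$ and let $m\to\infty$, then $\eps\searrow0$, then $n\to\infty$. The upper limit
is thus at most $-\us(\omega)$.

Conversely, $S(\cA_X|\oA_X)+S(\cA_X|\cA_X'\cap\cA_V)\ge0$ for $X\subset V$, since the three
matrix algebras commute. Hence $S(\cA_X|\oA_X)\ge-S(X|X^c)$, which bounds the lower limit.
\end{proof}

\begin{remark}\rm
We have no estimate of $r$ in \eqref{F-3.4}, and it may be much larger than $n$. None is needed,
because the conditioning regions $\Lambda_n^r+x_l$ are allowed to overlap. This is why no
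clustering assumption appears below.
\end{remark}

\section{A formula and bounds for the CNT entropy}

For $b\in\cA$ with $b\ge0$, the functional $\omega_b:=(b,\cdot\,)$ is positive, because $JbJ$ is
a positive element of $M'$. Also $\omega_b(1)=\omega(b)$ and $\omega_1=\omega$.

\begin{definition}\label{D-4.1}\rm
A \emph{measurement in $V$} is a finite family $(b_i)$ of even positive elements of $\cA_V$ with
sum $1$. We put
$$
C(V):=\sup\chi((\omega_{b_i});V),
$$
where the supremum is over all measurements in $V$.
\end{definition}

For spins, $C(V)$ is the classical correlation, in the sense of Henderson and Vedral \cite{HV},
between the matrix algebras $\cA_V$ and $\oA_V$. By Lemma \ref{L-3.3}, $C(V+x)=C(V)$.

\begin{thm}\label{T-4.2}
For every translation-invariant state $\omega$ of a spin or fermion lattice system,
\begin{align}\label{F-4.1}
h(\omega)=\lim_{n\to\infty}{C(\Lambda_n)\over n^\nu}.
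\end{align}
\end{thm}

\begin{proof}
{\it Lower bound.}\enspace
Let $(b_i)$ be a measurement in $\Lambda_n$. Tile $\Lambda_{kn}$ by the cubes $\Lambda_n+nz$,
$z\in\Lambda_k$. The elements
$$
b_\bi:=\prod_{z\in\Lambda_k}\tau_{nz}(b_{i_z}),\qquad\bi=(i_z)_{z\in\Lambda_k},
$$
are products of commuting positive elements and form a measurement in $\Lambda_{kn}$. Consider
the decomposition $(\omega_{b_\bi})$. Its $z$th marginal is $(\omega_{\tau_{nz}(b_i)})$, whose
Holevo quantity on $\Lambda_n+nz$ equals $\chi((\omega_{b_i});\Lambda_n)$. The measurement
$(b_\bi)$ has law $\lambda$ in the state $\omega$, and law $\bigotimes_z\lambda^z$ in the product
state of property (b). By monotonicity of relative entropy,
$$
\sum_zH(\lambda^z)-H(\lambda)=D\Bigl(\lambda\Big\|\bigotimes_z\lambda^z\Bigr)
\le k^\nu S(\Lambda_n)-S(\Lambda_{kn}).
$$
Therefore
$$
H_\omega(\Lambda_n+x:x\in\Lambda_{kn})
\ge k^\nu\bigl\{\chi((\omega_{b_i});\Lambda_n)-S(\Lambda_n)\bigr\}+S(\Lambda_{kn}).
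$$
Dividing by $(kn)^\nu$, letting $k\to\infty$ and optimizing over $(b_i)$, we get
$$
h(\omega)\ge n^{-\nu}\{C(\Lambda_n)-S(\Lambda_n)\}+s(\omega).
$$
Hence $h(\omega)\ge\limsup_nn^{-\nu}C(\Lambda_n)$.

\smallskip
{\it Upper bound.}\enspace
Fix $n$. Choose a basis $a_1,\dots,a_N$ of $\cA_{\Lambda_n}$ consisting of self-adjoint
contractions, each even or odd. Choose $\kappa$ such that
$\|\psi\|\le\kappa\sum_j|\psi(a_j)|$ for all functionals $\psi$ on $\cA_{\Lambda_n}$. Let $g$ be
a continuous, increasing and concave modulus of continuity, with $g(0)=0$, for the entropy on
the states of $\cA_{\Lambda_n}$. Given $\eps>0$, Lemma \ref{L-3.3} provides an $r$ such that
$Q_{\Lambda_n^r}(a_j,a_j)\le\eps^2$ for all $j$. For any $m$, put $V:=\Lambda_{m+n}^r$. By the
same lemma,
\begin{align}\label{F-4.2}
Q_V(\tau_x(a_j),\tau_x(a_j))\le\eps^2,\qquad x\in\Lambda_m,\ 1\le j\le N.
\end{align}

Let $(\omega_\bi)$ be any decomposition indexed by tuples $\bi=(i_x)_{x\in\Lambda_m}$. Let
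$\omega'_\bi$ be the even part of $\omega_\bi$, so that $(\omega'_\bi)$ is a decomposition with
the same weights. Let $\rho_\bi$ be the density of $\omega'_\bi$ on $\cA_V$ and $p$ the support
of $\rho_V$. Following the construction of the generalized conditional expectation in
\cite{AC}, put
$$
b_\bi:=\rho_V^{-1/2}\rho_\bi\rho_V^{-1/2}+\lambda_\bi(1-p).
$$
This is a measurement in $V$, and $(b_\bi,a)_V=\omega'_\bi(a)$ for $a\in\cA_V$. Taking $a=1$
shows that the decomposition $(\omega_{b_\bi})$ again has the weights $\lambda_\bi$.

Let $a=\tau_x(a_j)$. The numbers $\omega'_\bi(a)-\omega_{b_\bi}(a)=Q_V(b_\bi,a)$ are real. Form
$b:=\sum_\bi\pm b_\bi$ with their signs. Then $\|b\|\le1$, so $Q_V(b,b)\le(b,b)_V\le1$. The
Schwarz inequality for $Q_V$ and \eqref{F-4.2} give
\begin{align}\label{F-4.3}
\sum_\bi|\omega'_\bi(a)-\omega_{b_\bi}(a)|=Q_V(b,a)\le\eps.
\end{align}

Next we compare $\omega_\bi$ with $\omega'_\bi$. They agree on even elements. If $a_j$ is odd,
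split $\Lambda_m$ into its residue classes modulo $n\bZ^\nu$. Within one class the elements
$\tau_x(a_j)$ anticommute, so any signed sum of them has norm at most $m^{\nu/2}$. Thus for
every $j$,
\begin{align}\label{F-4.4}
\sum_{x\in\Lambda_m}|(\omega_\bi-\omega'_\bi)(\tau_x(a_j))|\le\lambda_\bi n^\nu m^{\nu/2}.
\end{align}

Put $\delta_x:=\sum_\bi\|(\omega_\bi-\omega_{b_\bi})|_{\cA_{\Lambda_n+x}}\|$. By \eqref{F-4.3}
and \eqref{F-4.4}, the average of $\delta_x$ over $x\in\Lambda_m$ is at most
$$
\delta:=\kappa N(\eps+n^\nu m^{-\nu/2}).
$$
The Shannon entropies in \eqref{F-2.6} are the same for $(\omega_\bi)$ and $(\omega_{b_\bi})$.
By the triangle inequality and the concavity of $g$, the Holevo quantities of their $x$th
marginals on $\Lambda_n+x$ differ by at most $g(\delta_x)$. Using concavity once more, and then
Lemma \ref{L-2.3}, we obtain
$$
\mathcal{E}((\omega_\bi))\le\mathcal{E}((\omega_{b_\bi}))+m^\nu g(\delta)
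\le C(\Lambda_{m+n+2r})+m^\nu g(\delta).
$$
Take the supremum over decompositions and let $m\to\infty$. This gives
$$
\lim_{m\to\infty}m^{-\nu}H_\omega(\Lambda_n+x:x\in\Lambda_m)
\le\liminf_{m\to\infty}m^{-\nu}C(\Lambda_m)+g(\kappa N\eps).
$$
Letting $\eps\searrow0$ and taking the supremum over $n$ proves \eqref{F-4.1}.
\end{proof}

The following estimate is familiar in quantum information theory; compare \cite{KW}.

\begin{lemma}\label{L-4.3}
For every finite set $V$, $C(V)\ge-S(\cA_V|\oA_V)$.
\end{lemma}

\begin{proof}
Let $(b_i)$ be even minimal projections of $\cA_V$ with sum $1$. For fermions the occupation
number basis provides them. Purify the state of $\cA_V\otimes\oA_V$ by a further matrix algebra
$B$. Conditioned on the minimal projection $Jb_iJ$, the state of $\cA_V\otimes B$ is pure, so its
two marginals have the same entropy. The marginal on $\cA_V$ is $\lambda_i^{-1}\omega_{b_i}$,
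and the marginals on $B$ average to the original state of $B$. By concavity,
$$
\sum_i\lambda_iS(\lambda_i^{-1}\omega_{b_i}|_{\cA_V})\le S(B)=S(\cA_V\vee\oA_V).
$$
Since $S(V)=S(\oA_V)$, the assertion follows.
\end{proof}

\begin{thm}\label{T-4.4}
For every translation-invariant state $\omega$ of a spin or fermion lattice system,
$$
\sup_n{S(\Lambda_n|\Lambda_n^c)\over n^\nu}=\us(\omega)\le h(\omega)
\le\min\{s(\omega),\,s(\omega)+\us(\omega)\}.
$$
In particular, $h(\omega)=s(\omega)$ whenever the mutual information
$S(\Lambda_n)-S(\Lambda_n|\Lambda_n^c)$ between a cube and its exterior is $o(n^\nu)$.
\end{thm}

\begin{proof}
The equality is in Lemma \ref{L-2.2}. The lower bound follows from Theorem \ref{T-4.2}, Lemma
\ref{L-4.3} and Proposition \ref{P-3.4}. The upper bound follows from Theorem \ref{T-4.2} and
Lemma \ref{L-2.3}. The hypothesis of the last statement says that $\us(\omega)=s(\omega)$.
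\end{proof}

\section{Equilibrium states}

An \emph{interaction} $\Phi$ assigns to each finite nonempty set $Y$ an even self-adjoint
element $\Phi(Y)\in\cA_Y$, with $\tau_x(\Phi(Y))=\Phi(Y+x)$. We assume only that it is
\emph{absolutely summable}:
\begin{align}\label{F-5.1}
\sum_{Y\ni0}\|\Phi(Y)\|<+\infty.
\end{align}
Put $U_V:=\sum_{Y\subset V}\Phi(Y)$ and fix $0\le\beta<+\infty$. The mean energy and the pressure
are
$$
e(\omega):=\lim_{n\to\infty}n^{-\nu}\omega(U_{\Lambda_n}),\qquad
P:=\lim_{n\to\infty}n^{-\nu}\log\Tr e^{-\beta U_{\Lambda_n}}.
$$
The Gibbs variational principle (see \cite[\S6.2]{BR} for spins and \cite{AM} for fermions)
states that $P$ is the maximum of $s(\omega)-\beta e(\omega)$ over the invariant states. The
maximizers are the \emph{equilibrium states}. Let
$$
w(X):=\sum_{Y\cap X\ne\emptyset,\ Y\not\subset X}\|\Phi(Y)\|.
$$
Truncating the sum \eqref{F-5.1} to finitely many terms shows that $w(\Lambda_n)=o(n^\nu)$.

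The next lemma is the thermal area law of \cite{WVHC}, which is also a form of local
thermodynamic stability \cite{AS}. We derive it from the variational principle, so that no time
evolution is required.

\begin{lemma}\label{L-5.1}
If $\omega$ is an equilibrium state, then
$S(\Lambda_n)-S(\Lambda_n|\Lambda_n^c)\le2\beta w(\Lambda_n)$ for every $n$.
\end{lemma}

\begin{proof}
Fix $r$ and put $W:=\Lambda_n^r$. Let $V$ be a cube tiled by $k$ translates $W+x_l$. Put
$X_l:=\Lambda_n+x_l$ and $K:=V\setminus\bigcup_lX_l$. Let $\psi$ be the product state of
property (b) for the partition $K,X_1,\dots,X_k$. By property (a),
$$
S(V)-S(K)\le\sum_l\{S(K\cup X_l)-S(K)\}\le k\{S(W)-S(W\setminus\Lambda_n)\}.
$$
Since $S(\psi)=S(K)+kS(\Lambda_n)$, this gives
\begin{align}\label{F-5.2}
S(\psi)-S(V)\ge k\{S(\Lambda_n)-S(W)+S(W\setminus\Lambda_n)\}.
\end{align}
The states $\psi$ and $\omega$ agree on $\Phi(Y)$ if $Y$ lies in $K$ or in a single $X_l$. Every
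other $Y\subset V$ meets some $X_l$ without being contained in it. Hence
\begin{align}\label{F-5.3}
|\psi(U_V)-\omega(U_V)|\le2kw(\Lambda_n).
\end{align}
The finite-volume Gibbs inequality and the equilibrium property of $\omega$ give, as
$k\to\infty$,
$$
S(\psi)-\beta\psi(U_V)\le\log\Tr e^{-\beta U_V}=S(V)-\beta\omega(U_V)+o(k).
$$
Combining this with \eqref{F-5.2} and \eqref{F-5.3}, we see that the expression in braces in
\eqref{F-5.2} is at most $2\beta w(\Lambda_n)$. Now let $r\to\infty$.
\end{proof}

\begin{thm}\label{T-5.2}
Let $\Phi$ be an absolutely summable interaction of a spin or fermion system on $\bZ^\nu$, and
let $0\le\beta<+\infty$. Then every equilibrium state $\omega$ satisfies
$$
h(\omega)=s(\omega).
$$
\end{thm}

\begin{proof}
By Lemma \ref{L-5.1} the mutual information is $o(n^\nu)$, so Theorem \ref{T-4.4} applies.
\end{proof}

The first part of the next corollary identifies the maximizers in the variational principle of
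\cite{Mor,AM}. In particular, it shows that maximizers always exist.

\begin{cor}\label{C-5.3}
Under the assumptions of Theorem \ref{T-5.2}, the following hold.
\begin{itemize}
\item[(1)] An invariant state $\omega$ satisfies $h(\omega)-\beta e(\omega)=P$ if and only if it
is an equilibrium state.
\item[(2)] For a spin system with $\sum_{Y\ni0}e^{c|Y|}\|\Phi(Y)\|<+\infty$ for some $c>0$,
every translation-invariant $\beta$-KMS state $\omega$ satisfies $h(\omega)=s(\omega)$.
\item[(3)] Let $\omega_1,\omega_2$ be equilibrium states of two such lattice systems on
$\bZ^\nu$, with possibly different interactions and temperatures. If an isomorphism between
their GNS von Neumann algebras preserves the states and intertwines the translations, then
$s(\omega_1)=s(\omega_2)$.
\end{itemize}
\end{cor}

\begin{proof}
(1) follows from $h\le s$ and Theorem \ref{T-5.2}. Under the hypothesis of (2), the invariant
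KMS states are exactly the equilibrium states \cite[Theorem 6.2.42]{BR}. For (3), the CNT
entropy depends only on the $W^*$-dynamical system in the GNS representation \cite{CNT,Hu,NS2}.
\end{proof}

\section{Closing remarks}

We have expressed the CNT entropy of every invariant state as a density of correlations between
a cube and its image under $J$, and have deduced that it equals the mean entropy in thermal
equilibrium. The interaction enters only through Lemma \ref{L-5.1}. The conclusion therefore
holds for any invariant state obeying an area law for the mutual information.

The condition $\us(\omega)=s(\omega)$ is sufficient but not necessary. A classical process,
viewed as a diagonal state of a spin chain, always has $h=s$, whereas the bilaterally
deterministic processes of \cite{OW} have $\us=0$ and can have positive entropy. Theorem
\ref{T-5.2} makes no assertion at $\beta=+\infty$. We also do not know whether $C(\Lambda_n)$ in
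\eqref{F-4.1} can always be replaced by the larger quantity $H_\omega(\Lambda_n)$.

\appendix

\section{A separating state with $h(\omega)<s(\omega)$}

In this appendix $\cA$ is the spin algebra with $\nu=1$ and $d=2$. We add weak noise to a
concatenation of quantum codes of growing length. Concatenated codes of this kind, with
positive rate, are used for fault-tolerant computation in \cite{YK}.

\subsection{Concatenated codes}

For each $j\ge3$ there is a code of distance $3$ that encodes $2^j-j-2$ qubits in $2^j$ qubits
\cite{Go}. Distance $3$ means that the code projection $E$ satisfies $EaE\in\bC E$ for every
operator $a$ acting on at most two letters. By \cite{KL}, there is then a channel that undoes,
on the code space, any channel acting on a single unknown letter.

Fix $j_0\ge2$ and put
$$
n_k:=2^{j_0+k},\qquad N_k:=n_1\cdots n_k,\qquad
R_k:=\prod_{l=1}^k\biggl(1-{j_0+l+2\over n_l}\biggr).
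$$
Then $R_k$ decreases to a number $R$, and $R\to1$ as $j_0\to\infty$. We define subspaces
$\cH_k\subset(\bC^2)^{\otimes N_k}$ of dimension $2^{R_kN_k}$, starting from $\cH_0:=\bC^2$.
Identify $\cH_{k-1}$ with a register of qubits and take $n_k$ copies of it. For each position in
the register, impose the code of length $n_k$ on the $n_k$ qubits in that position. The
resulting space $\cH_k\subset\cH_{k-1}^{\otimes n_k}$ has distance $3$ as a code whose letters
are the copies of $\cH_{k-1}$. An interval of length $N_k$ carrying $\cH_k$ is called a
\emph{$k$-block}.

Our noise acts independently at each site, and applies each of the three Pauli matrices with
probability $\delta/3$, where $0<\delta<1$. Let $H_\delta$ be the Shannon entropy of
$(1-\delta,\delta/3,\delta/3,\delta/3)$.

\begin{lemma}\label{L-A.1}
There are channels $\cR_k$ on a $k$-block such that, with probability at least $1-\delta_k$, the
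random Pauli error followed by $\cR_k$ is the identity channel on $\cH_k$. If $\delta$ is small
enough, depending on $j_0$, then $n_{k+1}\delta_k\to0$.
\end{lemma}

\begin{proof}
Take $\cR_0:=\mathrm{id}$ and $\delta_0:=\delta$. Inductively, we arrange that the output of
$\cR_k$ is always supported in $\cH_k$. Let $\cR_k$ apply $\cR_{k-1}$ to each $(k-1)$-block and
then correct one letter of $\cH_k$. This succeeds unless $\cR_{k-1}$ fails on at least two
blocks. By independence we may take $\delta_k:=n_k^2\delta_{k-1}^2$. Thus
$$
2^{-k}\log\delta_k\le\log\delta+\sum_{l=1}^\infty2^{1-l}\log n_l,
$$
and the right-hand side is negative for small $\delta$.
\end{proof}

\subsection{The example}

For any state $\psi$ and finite sets $X\subset V$, put
$$
G_\psi(X;V):=S_\psi(X)+S_\psi(V)-S_\psi(V\setminus X).
$$
This is the mutual information between $X$ and a system purifying $\psi|_{\cA_V}$. It lies
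between $0$ and $2|X|\log2$, increases with $X$, and decreases with $V$ to the limit
$G_\psi(X):=S_\psi(X)+S_\psi(X|X^c)$. It is unchanged by unitaries on $X$, and does not decrease
under channels on $V\setminus X$. The usual bounds for the entropy of a mixture give
\begin{align}\label{F-A.1}
G_{\sum_ip_i\psi_i}(X;V)\le\sum_ip_iG_{\psi_i}(X;V)+2H(p),
\end{align}
and the same holds for the limit $G_\psi(X)$.

\begin{thm}\label{T-A.2}
For every $\eps>0$ there is a translation-invariant state $\omega$ of the spin-$1/2$ chain whose
GNS vector is separating for $\pi_\omega(\cA)''$ and which satisfies
$$
s(\omega)>\log2-\eps,\qquad h(\omega)<\eps.
$$
\end{thm}

\begin{proof}
Choose $j_0$ with $R\log2>\log2-\eps$. Then choose $\delta$ as in Lemma \ref{L-A.1} and with
$4H_\delta<\eps$. Partition $\bZ$ into $k$-blocks, put the maximally mixed state of $\cH_k$ on
each, and average this product state over the $N_k$ translations. The result $\ffi_k$ has mean
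entropy $R_k\log2$. Let $\ffi$ be a weak* limit point of $(\ffi_k)$, and let $\omega$ be obtained
from $\ffi$ by the noise. Mean entropy is upper semicontinuous, and the noise cannot decrease
local entropies. Hence $s(\omega)\ge s(\ffi)\ge R\log2$.

Let $u$ be a finite product of Pauli matrices. Multiplying the random error by $u$ changes its
law by a bounded density, so $\omega(u^*\cdot u)\le c_u\omega$ for a constant $c_u$. If
$x\in\pi_\omega(\cA)''$ annihilates the GNS vector $\Omega$, it therefore annihilates every
$\pi_\omega(u)\Omega$. These vectors are total, so $x=0$. Thus $\Omega$ is separating.

It remains to estimate $h(\omega)$. Fix $k$. For $l\ge k+1$, the state $\ffi_l$ is an average of
$N_{k+1}$ states, one for each partition $y$ of $\bZ$ into $(k+1)$-blocks. The state belonging
to $y$ is supported in $\cH_{k+1}$ on every block of $y$. By compactness, $\ffi$ is an average
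of states $\ffi^y$ with the same property. Let $\omega^y$ be their images under the noise.

Given $y$, let $X$ be the union of the at most two $k$-blocks that meet $\Lambda_{N_k}$, and let
$V$ be the union of the at most two $(k+1)$-blocks that meet it. The projection $E$ onto the code
spaces in $V$ satisfies $E\cA_XE=\bC E$, by the distance property. So $X$ is uncorrelated with
any system purifying $\ffi^y|_{\cA_V}$, that is,
\begin{align}\label{F-A.2}
G_{\ffi^y}(X;V)=0.
\end{align}

Let $\psi$ be the state $\ffi^y|_{\cA_V}$ with noise applied only on $V\setminus X$. Decomposing
according to the error in $X$ and using \eqref{F-A.1}, we get
$$
G_{\omega^y}(\Lambda_{N_k})\le G_{\omega^y}(X;V)\le G_\psi(X;V)+4N_kH_\delta.
$$
Now apply $\cR_k$ to every $k$-block in $V\setminus X$. By Lemma \ref{L-A.1}, this turns $\psi$
into $(1-p)\ffi^y|_{\cA_V}+p\psi'$ for some state $\psi'$ and some $p\le2n_{k+1}\delta_k$. Since
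these channels do not decrease $G$, \eqref{F-A.1} and \eqref{F-A.2} give
$$
G_\psi(X;V)\le8n_{k+1}\delta_kN_k\log2+2\log2.
$$
A last application of \eqref{F-A.1}, to the average over $y$, yields
$$
{G_\omega(\Lambda_{N_k})\over N_k}
\le4H_\delta+8n_{k+1}\delta_k\log2+{2\log(2N_{k+1})\over N_k}.
$$
As $k\to\infty$, the left-hand side tends to $s(\omega)+\us(\omega)$ and the right-hand side to
$4H_\delta$. Theorem \ref{T-4.4} now gives $h(\omega)\le4H_\delta<\eps$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} L. Accardi and C. Cecchini, Conditional expectations in von Neumann algebras and a
theorem of Takesaki, {\it J. Funct. Anal.} {\bf 45} (1982), 245--273.

\bibitem{Ar} H. Araki, Relative entropy for states of von Neumann algebras II, {\it Publ. Res.
Inst. Math. Sci.} {\bf 13} (1977), 173--192.

\bibitem{AM} H. Araki and H. Moriya, Equilibrium statistical mechanics of fermion lattice
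systems, {\it Rev. Math. Phys.} {\bf 15} (2003), 93--198.

\bibitem{AS} H. Araki and G. L. Sewell, KMS conditions and local thermodynamical stability of
quantum lattice systems, {\it Comm. Math. Phys.} {\bf 52} (1977), 103--109.

\bibitem{BR} O. Bratteli and D. W. Robinson, {\it Operator Algebras and Quantum Statistical
Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem{CNT} A. Connes, H. Narnhofer and W. Thirring, Dynamical entropy of $C^*$ algebras and
von Neumann algebras, {\it Comm. Math. Phys.} {\bf 112} (1987), 691--719.

\bibitem{CS} A. Connes and E. St\o rmer, Entropy for automorphisms of II$_1$ von Neumann
algebras, {\it Acta Math.} {\bf 134} (1975), 289--306.

\bibitem{GN} V. Ya. Golodets and S. V. Neshveyev, Gibbs states for AF algebras, {\it J. Math.
Phys.} {\bf 39} (1998), 6329--6344.

\bibitem{Go} D. Gottesman, Class of quantum error-correcting codes saturating the quantum
Hamming bound, {\it Phys. Rev. A} {\bf 54} (1996), 1862--1868.

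\bibitem{HV} L. Henderson and V. Vedral, Classical, quantum and total correlations, {\it J.
Phys. A} {\bf 34} (2001), 6899--6905.

\bibitem{Hi} F. Hiai, Quantum $f$-divergences in von Neumann algebras I. Standard
$f$-divergences, {\it J. Math. Phys.} {\bf 59} (2018), 102202.

\bibitem{Hu} T. Hudetz, Spacetime dynamical entropy of quantum systems, {\it Lett. Math. Phys.}
{\bf 16} (1988), 151--161.

\bibitem{KL} E. Knill and R. Laflamme, Theory of quantum error-correcting codes, {\it Phys. Rev.
A} {\bf 55} (1997), 900--911.

\bibitem{KW} M. Koashi and A. Winter, Monogamy of quantum entanglement and other correlations,
{\it Phys. Rev. A} {\bf 69} (2004), 022309.

\bibitem{Ko1} H. Kosaki, Interpolation theory and the Wigner--Yanase--Dyson--Lieb concavity,
{\it Comm. Math. Phys.} {\bf 87} (1982), 315--329.

\bibitem{Ko2} H. Kosaki, Relative entropy of states: a variational expression, {\it J. Operator
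Theory} {\bf 16} (1986), 335--348.

\bibitem{LL} R. Liu and L. van Luijk, An entropic characterization of Haag duality,
arXiv:2609.13550.

\bibitem{Moh} A. Mohari, Translation invariant state and its mean entropy-I, arXiv:1705.11038.

\bibitem{Mor} H. Moriya, Variational principle and the dynamical entropy of space translation,
{\it Rev. Math. Phys.} {\bf 11} (1999), 1315--1328.

\bibitem{NS1} S. Neshveyev and E. St\o rmer, The variational principle for a class of
asymptotically abelian $C^*$-algebras, {\it Comm. Math. Phys.} {\bf 215} (2000), 177--196.

\bibitem{NS2} S. Neshveyev and E. St\o rmer, {\it Dynamical Entropy in Operator Algebras},
Springer, 2006.

\bibitem{OP} M. Ohya and D. Petz, {\it Quantum Entropy and Its Use}, Springer, 1993.

\bibitem{OW} D. S. Ornstein and B. Weiss, Every transformation is bilaterally deterministic,
{\it Israel J. Math.} {\bf 21} (1975), 154--158.

\bibitem{Pa} Y. M. Park, Dynamical entropy of generalized quantum Markov chains, {\it Lett.
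Math. Phys.} {\bf 32} (1994), 63--74.

\bibitem{SV} E. St\o rmer and D. Voiculescu, Entropy of Bogoliubov automorphisms of the
canonical anticommutation relations, {\it Comm. Math. Phys.} {\bf 133} (1990), 521--542.

\bibitem{WVHC} M. M. Wolf, F. Verstraete, M. B. Hastings and J. I. Cirac, Area laws in quantum
systems: mutual information and correlations, {\it Phys. Rev. Lett.} {\bf 100} (2008), 070502.

\bibitem{Wo} S. L. Woronowicz, On the purification of factor states, {\it Comm. Math. Phys.}
{\bf 28} (1972), 221--235.

\bibitem{Xu} F. Xu, On relative entropy and global index, {\it Trans. Amer. Math. Soc.}
{\bf 373} (2020), 3515--3539.

\bibitem{YK} H. Yamasaki and M. Koashi, Time-efficient constant-space-overhead fault-tolerant
quantum computation, {\it Nature Phys.} {\bf 20} (2024), 247--253.

\end{thebibliography}

\end{document}
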